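\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{exmp*}{Example}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\hh}{\mathfrak{h}}
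\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Actions of diffeomorphism groups in all dimensions]{Structure theorems for actions of diffeomorphism groups in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed $m$-manifold. Chen and Mann proved that a connected manifold $N$ with a nontrivial, continuous, differentiable action of $\Diff_0(M)$ fibers over $M$, provided that $\dim(N)<2m$. We prove a structure theorem with no restriction on dimension: $N$ is the image of a fiber bundle over $M$ under an open, proper, equivariant map which is at most $\dim(N)/m$ to one. We then find, for every $M$, the exact range in which some finite cover of $N$ must fiber equivariantly over $M$. It is $\dim(N)<3m$, except for surfaces, where it is $\dim(N)<4$. Finally, $N$ maps equivariantly to a symmetric product of $M$ whenever $\dim(N)<m(m-2)/4$. This quadratic order is optimal, since $\Diff_0(M)$ always acts smoothly on a closed, simply connected manifold of dimension $2m(m+1)+6$.
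\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, smooth manifold of dimension $m\geq 1$, and let $G=\Diff^r_0(M)$, where $0\le r\le\infty$. Let $N$ be a connected smooth manifold of dimension $n$, without boundary but possibly noncompact. By a {\em $C^1$ action} we mean a continuous homomorphism $G\to\Diff^1(N)$, and by a {\em smooth action} a continuous homomorphism $\Diff_0^\infty(M)\to\Diff^\infty(N)$. How much of $M$ can be seen in a manifold which carries such an action?

Chen and Mann \cite[Theorem 1.2]{CM} showed that if $n<2m$, then a nontrivial $C^1$ action has no global fixed point and makes $N$ a topological fiber bundle over $M$. This paper describes what happens for all larger $n$. Write $\exp_k(M)$ for the space of nonempty subsets of $M$ with at most $k$ points, with the Hausdorff metric.

\begin{thm}[Structure theorem in all dimensions]\label{thm:all}
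Suppose that $N$ has a nontrivial $C^1$ action of $G$, and let $k=\lfloor n/m\rfloor$. Then the action has no global fixed point, and there is a canonical continuous, equivariant map $\sigma:N\to\exp_k(M)$. The space
\[\widehat N=\{(y,x)\in N\times M: x\in\sigma(y)\}\]
is a topological fiber bundle over $M$, and $\widehat N\to N$ is an open, proper, equivariant surjection which is at most $k$ to one.
\end{thm}

For $n<2m$ we have $\widehat N=N$, and we recover the fibration of \cite{CM}. In general the sheets of $\widehat N$ may run together, and one would like to replace $\widehat N$ by a true covering space. We determine the dimensions in which this is always possible. Set
\[\nu(m)=3m\quad\text{for }m\neq2,\qquad \nu(2)=4.\]

\begin{thm}[Virtual fibering]\label{thm:virtual}
Suppose that $N$ has a nontrivial $C^1$ action of $G$ and $n<\nu(m)$. Then the action lifts to a cover $N'$ of $N$ of degree at most two, for which there is an equivariant topological fiber bundle $N'\to M$. The fiber is a topological manifold.
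\end{thm}

\begin{thm}[Sharpness]\label{thm:sharp}
For every $M$ and every $n\geq\nu(m)$, there is a nontrivial smooth action on a closed, connected $n$-manifold $N$ such that no cover of $N$ to which the action lifts has a continuous equivariant map to $M$. Moreover $\pi_1(N)$ is abelian. Thus, if $\pi_1(M)$ is not virtually abelian, no finite cover of $N$ fibers over $M$ in any way.
\end{thm}

The first two examples are a smooth action of $\Diff^\infty_0(S^1)$ on $S^3$, and a smooth action of $\Diff_0^\infty(S^2)$ on a manifold homeomorphic to $\C\mathrm{P}^2$.

\subsection{History and motivating questions}
Rubin \cite{Rubin} asked when an embedding of $\Homeo(X)$ in $\Homeo(Y)$ forces $X$ to be a continuous image of $Y$ in some sense. For diffeomorphism groups, Ghys \cite{Ghys} asked whether an embedding forces $m\le n$. Hurtado \cite{Hurtado} proved this for $C^\infty$ diffeomorphisms and treated the case $m=n$. He also asked how general actions are assembled from bundles over configuration spaces of $M$.

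The orbit classification theorem of \cite{CM} identifies the pieces: each orbit lies over the space of $j$-point configurations, for some $j\le n/m$. The question of how the orbits fit together is raised in \cite{CM}, and the structure theorems there answer it for $n<2m$, where only $j\le1$ occurs. Chen \cite{Chen} obtains more precise results for homeomorphism groups in the same range. Once $n\ge 2m$, the points of a configuration may collide, or conceivably disappear, as one passes to a limiting orbit. Theorem \ref{thm:all} says that they never disappear, and our other results describe the collisions. Differentiability on $N$ is essential here.

\begin{exmp*}
The group $\Diff^r_0(S^m)$ acts by homeomorphisms, without global fixed points, on the join $S^m*S^m=S^{2m+1}$. An interior point of the segment from $x$ to $x'$ lies over $\{x,x'\}$, and one of these two points is lost at each end of the segment. There is no continuous equivariant map to any $\exp_k(S^m)$.
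\end{exmp*}

\subsection{Further results}
Between the coverings of Theorem \ref{thm:virtual} and the finite-to-one maps of Theorem \ref{thm:all} lie the {\em ramified coverings} of Smith \cite{Smith}, whose sheets carry multiplicities that add when sheets collide. To give $\widehat N\to N$ this structure is to lift $\sigma$ to a symmetric product $\Sym^d(M)=M^d/S_d$. This can be done in a range which is quadratic in $m$.

\begin{thm}[Multiplicities]\label{thm:mult}
Suppose that $N$ has a nontrivial $C^1$ action of $G$, and that
\[n<\max\{3m,\ m(m-2)/4\}.\]
Then $\sigma$ lifts to a continuous equivariant map $N\to\Sym^d(M)$ for some $1\le d\le 2n/m$. If $N$ is closed, then $b_1(N)\ge b_1(M)$.
\end{thm}

\begin{thm}\label{thm:sc}
For every $M$, there is a nontrivial smooth action of $\Diff_0^\infty(M)$ on a closed, simply connected manifold of dimension $2m(m+1)+6$.
\end{thm}

Taking $M$ to be a torus shows that the range in Theorem \ref{thm:mult} has the optimal order of growth. We do not determine the optimal constant.

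\para{Application: fixed points and Euler characteristic}
The absence of global fixed points for arbitrary $n$ was proved in \cite{CM} when $m\ge3$, and was suspected there for $m=2$. Theorem \ref{thm:all} gives it for all $m$. The multiplicativity of the Euler characteristic in fiber bundles also has a counterpart in every dimension.

\begin{cor}\label{cor:euler}
If $N$ is closed and has a nontrivial $C^1$ action of $G$, then $\chi(M)$ divides $\lcm(1,\dots,k)\,\chi(N)$, where $k=\lfloor n/m\rfloor$.
\end{cor}

\para{Continuity}
As in \cite{CM}, continuity of the action is a hypothesis. By \cite{Hurtado}, it holds automatically for homomorphisms $\Diff_0^\infty(M)\to\Diff_0^\infty(N)$ with $N$ closed.

\para{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:support} proves Theorem \ref{thm:all}, using a variant of Thurston stability for local groups.
\item Section \ref{sec:weights} assigns a weight to each point of $\sigma(y)$.
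\item Sections \ref{sec:virtual} and \ref{sec:mult} use these weights to prove Theorems \ref{thm:virtual} and \ref{thm:mult}.
\item Section \ref{sec:euler} proves Corollary \ref{cor:euler}.
\item Section \ref{sec:examples} constructs the actions of Theorems \ref{thm:sharp} and \ref{thm:sc}.
\end{itemize}

\section{The support map}\label{sec:support}

\subsection{Preliminaries}
Until Section \ref{sec:examples} we fix a nontrivial $C^1$ action, written $(g,y)\mapsto gy$. All isotopies start at the identity. For $U\subset M$ open, let $G(U)$ be the group of endpoints of isotopies in $G$ with compact support in $U$. Let $G_y$ be the stabilizer of $y\in N$, and $\Stab(X)$ the setwise stabilizer of $X\subset M$. We use the following part of the orbit classification theorem.

\begin{thm}[Chen--Mann {\cite[Sections 2 and 3]{CM}}]\label{thm:CM}
For each $y\in N$ there is a finite set $X\subset M$, with $m|X|\le n$, such that $G(M-X)\subset G_y\subset\Stab(X)$.
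\end{thm}

Every finite set preserved by $G(M-X)$ lies in $X$, so $X$ is unique. We call it the {\em support} of $y$ and denote it by $\sigma(y)$. Uniqueness gives $\sigma(gy)=g\sigma(y)$. The support is empty exactly when $y$ is a global fixed point.

\begin{obs}\label{obs:basic}\
\begin{enumerate}
\item (Locality) If isotopies $g_t,h_t$ agree for all $t$ on a fixed neighborhood of $\sigma(y)$, then $g_1y=h_1y$.
\item For $U\subset M$ open, the set $\{y:\sigma(y)\cap U\ne\emptyset\}$ is open.
\item If $G$ acts continuously on a space $T$, any continuous equivariant map $p:T\to M$ is a fiber bundle. If $T=N$, then $p(y)\in\sigma(y)$.
\end{enumerate}
\end{obs}

\begin{proof}
For (1), note that $h_1^{-1}g_1\in G(M-\sigma(y))$. For (2), if $\sigma(y)$ meets $U$, then some $g\in G(U)$ moves $\sigma(y)$, and so moves $y$. It then moves every $z$ near $y$, and hence $\sigma(z)$ meets $U$. For (3), choose $h_x\in G$ depending continuously on $x$ near $x_0$, with $h_x(x_0)=x$. Then $(x,z)\mapsto h_xz$, for $z\in p^{-1}(x_0)$, is a local trivialization. Finally, $p(y)$ is fixed by $G(M-\sigma(y))$, so lies in $\sigma(y)$.
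\end{proof}

\subsection{Points of the support do not disappear}
The fixed point argument of \cite{CM} uses local rotations and the finiteness of $\pi_1(\SO(m))$ for $m\geq3$. We use instead a local copy of $\SL_2(\R)$, which exists in every dimension, together with the rescaling of displacements from Thurston's stability theorem \cite{ThurstonStab}.

\begin{prop}\label{prop:closed}
The set $\widehat N=\{(y,x):x\in\sigma(y)\}$ is closed in $N\times M$.
\end{prop}

\begin{proof}
Suppose that $y_i\to y$ and $x_i\in\sigma(y_i)$, but $x_i\to x\notin\sigma(y)$. Pass to a subsequence so that $\sigma(y_i)$ converges to a finite set $X$. Choose a coordinate neighborhood $B\cong\R^m$, with origin $x$, such that $\overline B\cap(X\cup\sigma(y))=\{x\}$. Let $D_t\subset B$ be the closed ball of radius $t$. For large $i$, the set $\sigma(y_i)\cap B$ is nonempty and lies in $D_{1/2}$.

The group $\Gamma$ of endpoints of smooth, compactly supported isotopies of $B$ fixes $y$. Its derivative $\Gamma\to\GL(T_yN)$ is trivial. Indeed, $\Gamma$ is simple \cite{ThurstonFol}, so otherwise the derivative would be injective. But $\Gamma$ contains pairwise commuting nonabelian subgroups $\Gamma_1,\Gamma_2,\dots$, and the centralizers of $\Gamma_1\cdots\Gamma_j$ in $\mathrm{End}(T_yN)$ would be an infinite, strictly decreasing sequence of linear subspaces.

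\para{A local action of $\SL_2(\R)$}
Let $\SL_2(\R)$ act locally on $\R^m$ by M\"obius transformations of the first coordinate. Multiply the generating vector fields by a compactly supported function equal to $1$ on $D_3$. For $g=\exp\xi$ near the identity, let $\bar g\in\Gamma$ be the time one map of the field obtained from $\xi$. Choose a compact, path connected identity neighborhood $V$, so small that $\bar g=g$ on $D_2$ for $g\in V^2$, and $h(D_1)\subset D_2$ for $h\in V$.

For $g,h\in V$, the diffeomorphism $(\overline{gh})^{-1}\bar g\bar h$ is the identity on $D_1$. Joining $g$ and $h$ to the identity in $V$ shows that it belongs to $G(B-D_{1/2})$. Therefore, for large $i$,
\[\overline{gh}\,y_i=\bar g\bar h\,y_i\qquad\text{for all }g,h\in V.\]
Work in coordinates on $N$ near $y$, and set $\delta_i(g)=\bar gy_i-y_i$. Uniformly for $g\in V^2$, we have $\bar gy_i\to y$, and the derivative of $z\mapsto\bar gz-z$ tends to zero as $z\to y$. Apply the mean value inequality to this map on the segment from $y_i$ to $\bar hy_i$. We obtain numbers $\eta_i\to0$ with
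\begin{equation}\label{eq:additive}
|\delta_i(gh)-\delta_i(g)-\delta_i(h)|\le\eta_i|\delta_i(h)|\qquad\text{for all }g,h\in V.
\end{equation}

\para{Rescaling}
Let $U$ be the exponential of a closed ball about $0$ in $\mathfrak{sl}_2(\R)$, with $U^{12}\subset V$, and let $\lambda_i=\max_U|\delta_i|$. Since $U$ contains nontrivial translations, which move the set $\sigma(y_i)\cap B$, we have $\lambda_i>0$. By \eqref{eq:additive}, $|\delta_i(g)+\delta_i(g^{-1})|\le\eta_i\lambda_i$ for $g\in U$. If $u$ is a product of three commutators of elements of $U$, then expanding this word of length $12$ by \eqref{eq:additive} gives
\[|\delta_i(u)|\le 17\eta_i\lambda_i.\]

Such products $u$ fill a neighborhood of the identity. To see this, note that $\mathfrak{sl}_2(\R)$ is perfect, so has a basis of the form $\mathrm{Ad}(a_j)\xi_j-\xi_j$ with $a_1,a_2,a_3\in U$, and apply the inverse function theorem to $\prod_j[a_j,\exp t_j\xi_j]$. Hence there is an integer $p$, independent of $i$, such that $u=\exp(\xi/p)$ is such a product for every $\xi$ in our ball. The powers $u,u^2,\dots,u^p=\exp\xi$ lie in $U$, so \eqref{eq:additive} gives $|\delta_i(\exp\xi)|\le p(1+\eta_i)|\delta_i(u)|$. Thus $\lambda_i\le17p(1+\eta_i)\eta_i\lambda_i$, which is false for large $i$.
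\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Since $M$ is compact, Proposition \ref{prop:closed} shows that $\widehat N\to N$ is proper, and that $\{y:\sigma(y)\subset U\}$ is open whenever $U$ is open. Taking $U=\emptyset$, the set of global fixed points is open. It is also closed and is not all of $N$, so it is empty. Observation \ref{obs:basic}(2) now shows that $\sigma:N\to\exp_k(M)$ is continuous and that $\widehat N\to N$ is open. Observation \ref{obs:basic}(3), applied to $\widehat N$, gives the bundle structure.
\end{proof}

\section{Local symmetries and weights}\label{sec:weights}

Local rotations and local linear maps were used in \cite[Section 7]{CM} to study the fibers of $N\to M$. Continuity of $\sigma$ lets us make them act on open subsets of $N$, whatever its dimension. We recall three classical facts.
\begin{enumerate}
\item[(F1)] A continuous action of a Lie group by $C^1$ diffeomorphisms is jointly $C^1$ \cite[\S5.1]{MZ}.
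\item[(F2)] If the group is compact, the action is linear in suitable $C^1$ coordinates near any fixed point \cite[\S5.2]{MZ}.
\item[(F3)] If the group is compact and the manifold is connected, there is a subgroup $H$ such that every stabilizer contains a conjugate of $H$, and the points with stabilizer conjugate to $H$ form an open dense set \cite[Theorem IV.3.1]{Bredon}.
\end{enumerate}
The local smoothness hypothesis in \cite{Bredon} follows from (F1), from (F2) applied to stabilizers, and from the inverse function theorem.

\subsection{Acting through a chart}
A {\em chart} is an open set $B\subset M$ together with a smooth identification $B\cong\R^m$. It {\em isolates} a point $x\in\sigma(y)\cap B$ if $\overline B\cap\sigma(y)=\{x\}$. Put
\[N_B=\{y\in N:\sigma(y)\text{ meets }B\text{ and is disjoint from }\overline B-B\}.\]
By Theorem \ref{thm:all}, this set is open, and $\sigma(y)\cap B$ varies continuously on it.

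Let $L$ be the universal cover of $\SL_m(\R)$. An element $a\in L\ltimes\R^m$ is represented by a path $a_t$ of affine maps. For $y\in N_B$, choose a smooth isotopy $g_t$ with compact support in $B$ that agrees with $a_t$ near $\sigma(y)\cap B$, and set $ay=g_1y$. By locality this does not depend on $g_t$. Nor does it depend on the path: a homotopy $a_{s,t}$ with fixed endpoints extends to a family $g_{s,t}$, and $s\mapsto g_{0,1}^{-1}g_{s,1}$ is an isotopy supported away from $\sigma(y)$. We can make $g_t$ agree with $a_t$ on any given compact subset of $B$, and depend smoothly on $a$ locally. It follows that we have defined a continuous action of $L\ltimes\R^m$ on $N_B$ by $C^1$ diffeomorphisms. We call it the action {\em through $B$}. Actions through charts with disjoint closures commute wherever both are defined.

\begin{lem}\label{lem:slice}
Let $Y\subset N_B$ be open and invariant under translations, and let $c:Y\to\R^m$ be continuous and translation equivariant. Then $Z=c^{-1}(0)\cong Y/\R^m$ has a $C^1$ manifold structure for which the quotient map $Y\to Z$ is a submersion.
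\end{lem}

\begin{proof}
The map $(v,z)\mapsto vz$ is a homeomorphism $\R^m\times Z\to Y$. The translation action is free and, by (F1), of class $C^1$. Its orbit maps are immersions, since a point at which a $C^1$ flow has zero velocity is fixed. If $T$ is a small disc transverse to an orbit, then $\R^m\times T\to Y$ is a $C^1$ diffeomorphism near the center of $\{0\}\times T$. Two points $t,t'\in T$ on the same orbit differ by the small translation $c(t')-c(t)$. So after shrinking $T$, the map $T\to Z$ is an open embedding. These maps form the required atlas.
\end{proof}

\begin{cor}\label{cor:fiber}
The fibers of a continuous equivariant map $p:N\to M$ are topological manifolds.
\end{cor}

\begin{proof}
Given $y$, take a chart $B$ with origin $p(y)$ that isolates this point of $\sigma(y)$. Apply Lemma \ref{lem:slice} with $Y=N_B\cap p^{-1}(B)$ and $c=p$.
\end{proof}

\subsection{Axes and weights}
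For the rest of this section assume $m\ge3$, and let $K=\Spin(m)\subset L$. For an affine subspace $A\subset\R^m$, let $R_A\subset K\ltimes\R^m$ be the connected subgroup covering the group of rotations which fix $A$ pointwise.

\begin{defn}
An {\em axis} of $y\in N_B$ is an affine subspace $A$ such that $R_A$, acting through $B$, fixes $y$. Let $d_B(y)$ be the least dimension of an axis of $y$. Let $w_B(y)$ be the maximum of $1+d_B$ on the component of $N_B$ containing $y$.
\end{defn}

Every hyperplane is an axis, so $d_B\le m-1$. An axis of dimension at most $m-2$ contains $\sigma(y)\cap B$, since a connected group preserving a finite set fixes it pointwise. To motivate the definition, consider $N=M^j$ with $j\le m$. Near a point of the small diagonal, a generic $j$-tuple spans a subspace of dimension $j-1$. So $w_B=j$ counts the points that have collided.

\begin{lem}\label{lem:generic}
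The function $w_B$ is locally constant, and equals $1+d_B$ on an open dense subset of $N_B$.
\end{lem}

\begin{proof}
The first assertion is immediate. Let $c(y)$ be the center of the smallest round ball containing $\sigma(y)\cap B$. This is continuous, and equivariant under $K\ltimes\R^m$. By Lemma \ref{lem:slice}, $Z_B=c^{-1}(0)\cong N_B/\R^m$ is a $C^1$ manifold. The group $K$ normalizes the translations, so acts on $Z_B$ by $C^1$ diffeomorphisms. The function $d_B$ is translation invariant. On $Z_B$ it depends only on the conjugacy class of the stabilizer in $K$, and does not increase when the stabilizer grows. Apply (F3) to each component of $Z_B$.
\end{proof}

\begin{lem}\label{lem:weight}
If $B$ and $B'$ both isolate $x\in\sigma(y)$, then $w_B(y)=w_{B'}(y)$.
\end{lem}

\begin{proof}
Changing coordinates by an isometry does not affect $d_B$, so we may assume that both charts have origin $x$ and induce the same orientation there. There is then a smooth isotopy $g_t$, supported near $x$ and fixing $x$, such that $g_1$ carries the coordinates of $B$ to those of $B'$ near $x$. For $z$ near $y$ and $A\supset\sigma(z)\cap B$, locality shows that $A$ is an axis of $z$ for $B$ if and only if the same subspace of $\R^m$ is an axis of $g_1z$ for $B'$. So $d_B(z)=d_{B'}(g_1z)$, and Lemma \ref{lem:generic} gives $w_B(y)=w_{B'}(g_1y)$. Finally, $g_ty$ is a path in $N_{B'}$ from $y$ to $g_1y$.
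\end{proof}

We call this common value the {\em weight} $w(y,x)$. If $B$ isolates $x\in\sigma(y)$, and a point $z$ near $y$ has just one support point $x'$ in $B$, then $w(z,x')=w(y,x)$. Following a path in $G$, we deduce that $w(gy,gx)=w(y,x)$.

To compare weights before and after a collision, let $y\in N_B$ and $\sigma(y)\cap B=\{x_1,\dots,x_p\}$. By {\em subcharts at $y$} we mean charts $B_i\ni x_i$, with disjoint closures contained in $B$, whose coordinates agree with those of $B$ near $x_i$. Locality gives the following.

\begin{obs}\label{obs:product}
Let $z$ be near $y$, and let $A\supset\sigma(z)\cap B$. On the set of points with support $\sigma(z)$, the actions of $R_A$ through $B_1,\dots,B_p$ commute, and their product is the action of $R_A$ through $B$.
\end{obs}

\section{Virtual fibering}\label{sec:virtual}

This section proves Theorem \ref{thm:virtual}. By Observation \ref{obs:basic}(3) and Corollary \ref{cor:fiber}, it suffices to find a cover $N'$ of degree at most two, a lift of the action, and a continuous equivariant map $N'\to M$.

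For $m=2$ we have $k=1$, so $\sigma$ is such a map. For $M=\R/\Z$ we have $k\le2$, and $\exp_2(M)$ is the quotient of the annulus
\begin{equation}\label{eq:annulus}
\mathbb A=\{(a,b)\in\R^2:a\le b\le a+1\}/\Z(1,1)
\end{equation}
by the free involution $(a,b)\mapsto(b,a+1)$. The group $G$ acts on $\mathbb A$ using lifts to $\R$, and $(a,b)\mapsto a$ is equivariant. Pull back this double cover by $\sigma$, and take a component.

From now on assume $m\ge3$ and $n<3m$. Then $N=N_1\sqcup N_2$, where $N_j=\{y:|\sigma(y)|=j\}$. The set $N_2$ is open, and $\widehat N$ restricts to a double cover of it. We will show that this cover either has an equivariant section or extends over $N$.

\subsection{The total weight}

\begin{lem}\label{lem:one}
If $y\in N_2$, then at least one point of $\sigma(y)$ has weight $1$.
\end{lem}

\begin{proof}
Take charts $B_1,B_2$ with disjoint closures isolating the two points, and suppose that both weights exceed $1$. By Lemma \ref{lem:generic}, some nearby $z$ has $d_{B_1}(z)>0$ and $d_{B_2}(z)>0$. Move the origins of the charts to the points of $\sigma(z)$. Then $L\times L$ acts through the two charts, and neither factor fixes $z$. Let $O$ be the orbit of $z$, regarded as a homogeneous space. The orbit of $z$ under $(L\ltimes\R^m)^2$ has dimension $2m+\dim O$, so $\dim O\le m-1$.

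It is classical that a proper subalgebra of $\mathfrak{sl}_m(\R)$ has codimension at least $m-1$. So each factor has open orbits in $O$, and is therefore transitive on $O$. An element of the second factor which fixes $z$ commutes with the first factor, so fixes all of $O$. The stabilizer of $z$ in the second factor is thus a proper closed normal subgroup of $L$, hence discrete. This gives $\dim O=m^2-1$, a contradiction.
\end{proof}

Let $\omega(y)=\sum_{x\in\sigma(y)}w(y,x)$.

\begin{lem}\label{lem:two}
If $\sigma(y)$ lies in a chart $B$, then $\omega(y)=2$ if and only if $w_B(y)=2$. Consequently the set $\{\omega=2\}$ is either empty or all of $N$.
\end{lem}

\begin{proof}
For $y\in N_1$ the equivalence holds by definition. Let $y\in N_2$, and take subcharts $B_1,B_2$ at $y$. For $z$ near $y$, let $\ell$ be the line through the two points of $\sigma(z)$. It is the only possible axis of dimension at most one for $B$. Let $K_i$ be the group of rotations about the $i$th point of $\sigma(z)$, acting through $B_i$.

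If both weights of $y$ are $1$, then $K_1$ and $K_2$ fix $z$, for every $z$ near $y$. By Observation \ref{obs:product}, $\ell$ is an axis of $z$, and so $w_B(y)=2$.

Otherwise, by Lemma \ref{lem:one}, we may number the points and choose $z$ so that $K_1$ fixes $z$ and $K_2$ does not. Suppose that $w_B(y)=2$. The orbit $K_2z$ is connected, so $\ell$ is an axis of each of its points. Since $K_1$ acts trivially on $K_2z$, Observation \ref{obs:product} shows that the subgroup $R_\ell\subset K_2$ acts trivially on $K_2z$ too. The conjugates of $R_\ell$ generate $K_2$, so $K_2$ fixes $z$, a contradiction.

Every finite set lies in a chart, and $w_B$ is locally constant. Hence $\{\omega=2\}$ is open and closed.
\end{proof}

\subsection{Construction of the cover}

\begin{proof}[Proof of Theorem \ref{thm:virtual} for $m\ge3$]
Suppose first that $\{\omega=2\}$ is empty. By Lemma \ref{lem:one}, each $y\in N_2$ has exactly one support point of weight greater than $1$. Call it $p(y)$. For $y\in N_1$, let $p(y)$ be the point of $\sigma(y)$. This map is equivariant. It is continuous on $N_2$ because the weights are locally constant there, and it is continuous at points of $N_1$ because $\sigma$ is. We take $N'=N$.

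Now suppose that $\omega=2$ everywhere. Fix a Riemannian metric on $M$ and a small $\epsilon>0$. Let $\Omega$ be the set of $y\in N$ for which
\[\sigma(y)=\{\exp_x(v),\exp_x(-v)\}\quad\text{with }x\in M,\ v\in T_xM,\ |v|<\epsilon.\]
This is an open neighborhood of $N_1$, on which the midpoint $x=b(y)$ and the pair $\pm v$ depend continuously on $y$. Take a chart $B$ agreeing with normal coordinates on the $2\epsilon$-ball about $x$. Then $b^{-1}(x)$ is an open $K$-invariant subset of the manifold $Z_B$ from the proof of Lemma \ref{lem:generic}. By locality, this defines an action of $K_x=\Spin(T_xM)$ on $b^{-1}(x)$ which does not depend on the chart.

These actions form a locally trivial family. Indeed, choose an orthonormal frame field on a small neighborhood $U$ of $x_0$. By isotopy extension, there are smooth $h_x\in G$, depending continuously on $x\in U$, which carry normal coordinates on the $2\epsilon$-ball about $x_0$ to those about $x$. The map $(x,z)\mapsto h_xz$ is a homeomorphism $U\times b^{-1}(x_0)\to b^{-1}(U)$ intertwining the actions of $K_{x_0}$ and $K_x$.

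\para{Away from the points fixed by all rotations}
Let $F$ be the set of $y\in\Omega$ fixed by $K_{b(y)}$. It is closed in $\Omega$ and contained in $N_1$, so it is closed in $N$. By Lemma \ref{lem:two}, each $y\in\Omega-F$ is fixed by the rotations about some line $\ell(y)$ through the origin of $T_{b(y)}M$. This line is unique, because $\so(m-1)$ is a maximal subalgebra of $\so(m)$ for $m\ge3$. The map $y\mapsto\ell(y)$ has closed graph and takes values in the compact space of tangent lines to $M$, so it is continuous.

The two unit vectors of $\ell(y)$ define a double cover of $\Omega-F$. On $\Omega\cap N_2$ we have $\ell(y)=\R v$, and $u\mapsto\exp_{b(y)}(|v|u)$ identifies this cover with $\widehat N$. Gluing it to the restriction of $\widehat N$ over $N_2$, we obtain a double cover of $N-F$.

\para{Extension over $F$}
In the trivialization above, $F$ is the product of $U$ with the fixed set of $K$ in $b^{-1}(x_0)$. This fixed set is nowhere dense, by Lemmas \ref{lem:generic} and \ref{lem:two}. By (F2) it is therefore locally the fixed subspace of a nontrivial representation of $K$. Such a subspace has codimension at least three, since $K$ is connected and semisimple. Thus $F$ is locally flat of codimension at least three in $N$, and $\pi_1(N-F)\to\pi_1(N)$ is an isomorphism. Our cover extends to a double cover $N'\to N$.

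Define $p:N'\to M$ to be the projection $\widehat N\to M$ over $N_2$, and the unique support point over $N_1$. As before, $p$ is continuous. Each path in $G$ gives an isotopy of $N$, which lifts to $N'$. Over $N_2$ this lift is the natural isotopy of $\widehat N$. In particular, a loop in $G$ yields a deck transformation which is trivial over $N_2$, and so is trivial if $N_2\neq\emptyset$. In that case the action lifts to $N'$ and $p$ is equivariant, and we pass to a component if necessary. If $N_2=\emptyset$, then $\sigma$ itself maps $N$ to $M$.
\end{proof}

\section{Multiplicities}\label{sec:mult}

We prove Theorem \ref{thm:mult} by showing that weights add under collisions. The bound on $n$ is used to find axes of small dimension.

\subsection{Large subalgebras}
Statements like the next one go back to Hsiang and Hsiang \cite{HH}. We include a direct proof of the version we need.

\begin{lem}\label{lem:large}
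Let $\hh\subset\so(m)$ be a subalgebra of codimension less than $m(m-6)/4$. Then there is an $\hh$-invariant subspace $V\subset\R^m$ with $\dim V>m/2+3$ and $\so(V)\subset\hh$.
\end{lem}

\begin{proof}
We first show that a proper subalgebra $\mathfrak k\subset\so(j)$ which is irreducible on $\R^j$ has codimension $q\ge j(j-6)/4$. Use the inner product $-\tr(XY)$, and let $Y_1,\dots,Y_q$ be an orthonormal basis of $\mathfrak k^\perp$. The operator $\ad Y_s$ is skew, maps $\mathfrak k$ into $\mathfrak k^\perp$, and has squared Hilbert--Schmidt norm $j-2$. So its restriction to $\mathfrak k^\perp$ accounts for at least half of this quantity, and
\[\frac{(j-2)q}{2}\le\sum_{s,t}|[Y_s,Y_t]|^2=2\tr(C^2)-2\sum_{s,t}\tr(Y_sY_tY_sY_t),\qquad C=-\sum_sY_s^2.\]
The matrix $C$ is symmetric, commutes with $\mathfrak k$, and has trace $q$. Hence $C=(q/j)I$. The tensor $T_{abcd}=\sum_s(Y_s)_{ab}(Y_s)_{cd}$ has $|T|^2=q$. The last double sum equals $\sum T_{abcd}T_{bcda}$, so has absolute value at most $q$. Thus $(j-2)q/2\le2q^2/j+2q$, which is the claimed bound.

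Now let $q$ denote the codimension of $\hh$. Decompose $\R^m$ into orthogonal irreducible summands, and let $V$ be one of largest dimension $j$. Counting off-diagonal blocks gives $q\ge m(m-j)/2$, so $j>m/2+3$. In particular $j\ge7$. If the image of $\hh$ in $\so(V)$ were proper, we would have
\[q\ge j(m-j)+\frac{j(j-6)}4=\frac{m(m-6)}4+\frac{(m-j)(3j-m+6)}4,\]
contrary to the hypothesis. So $\hh$ surjects onto $\so(V)$. The kernel of $\hh\to\so(V^\perp)$ is then an ideal of the simple algebra $\so(V)$. It is nonzero because $\dim V>\dim V^\perp$, so it is all of $\so(V)$.
\end{proof}

\subsection{Additivity of weights}
In this subsection assume $n<m(m-2)/4$. Since $n\ge m$, this forces $m\ge7$.

\begin{lem}\label{lem:axis}
Each $y\in N_B$ has an axis $A_B(y)$ of dimension less than $m/2-3$ which is contained in every axis of dimension less than $m/2$.
\end{lem}

\begin{proof}
Translate so that $y\in Z_B$. The stabilizer of $y$ in $K\ltimes\R^m$ then lies in $K$. Its Lie algebra $\hh$ has codimension at most $n-m<m(m-6)/4$ in $\so(m)$. Take $V$ from Lemma \ref{lem:large}, and put $A_B(y)=V^\perp$. If $A$ is an axis of dimension less than $m/2$, then $A$ contains $0$ and $\so(A^\perp)\subset\hh$. So $V\cap A^\perp$ is a nonzero $\so(A^\perp)$-invariant subspace of $A^\perp$, and hence $A^\perp\subset V$.
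\end{proof}

\begin{prop}\label{prop:add}
For every chart $B$ and $y\in N_B$, we have $w_B(y)=\sum_{x\in\sigma(y)\cap B}w(y,x)$.
\end{prop}

\begin{proof}
Take subcharts $B_1,\dots,B_p$ at $y$. For $z$ near $y$, write $A=A_B(z)$ and $A_i=A_{B_i}(z)$. We claim that $A$ is the affine span of $A_1,\dots,A_p$.

By Observation \ref{obs:product}, the group $(R_A)^p$ acts on the points with support $\sigma(z)$, and the stabilizer of $z$ contains the diagonal. So the intersection of this stabilizer with the $i$th factor is normal in $R_A$. It contains $R_A\cap R_{A_i}$. The subspaces $A$ and $A_i$ both contain $\sigma(z)\cap B_i$, so their span has codimension greater than $6$, and $R_A\cap R_{A_i}$ has positive dimension. Since $R_A$ is connected with simple Lie algebra, the whole $i$th factor fixes $z$. That is, $A$ is an axis for $B_i$, and $A\supset A_i$ by Lemma \ref{lem:axis}. Conversely, the span of the $A_i$ is an axis for each $B_i$, and hence for $B$. Since it lies in $A$, it equals $A$. This proves the claim.

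Put $w_i=w_{B_i}(y)$. By Lemma \ref{lem:generic}, there is a nonempty open set $O$ near $y$ on which $\dim A=w_B(y)-1$ and $\dim A_i=w_i-1$ for all $i$. Acting on $z\in O$ by small isometries $a_i$ through the charts $B_i$ keeps $z$ in $O$, and replaces each $A_i$ with $a_iA_i$. We can thus put the $A_i$ in general position, so that their span has dimension $\min\{m,\sum w_i-1\}$. This span has dimension $w_B(y)-1<m$, and so $w_B(y)=\sum w_i$.
\end{proof}

\subsection{The map to the symmetric product}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
If $n<3m$, let $\mu$ be the map $\sigma:N\to\exp_2(M)=\Sym^2(M)$. Otherwise, define $\mu(y)$ to be the formal sum $\sum_{x\in\sigma(y)}w(y,x)[x]$. This is equivariant. By Proposition \ref{prop:add}, the mass that $\mu$ gives to a chart $B$ is locally constant on $N_B$. Applying this to small charts about the points of $\sigma(y)$, we see that the total mass $d$ is constant and that $\mu:N\to\Sym^d(M)$ is continuous.

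To bound $d$ in the second case, choose $B$ and $z$ with $\sigma(z)\subset B$ and $\dim A_B(z)=d-1$. Then $d-1<m/2$. The orbit of $z$ under $K\ltimes\R^m$ maps equivariantly onto the space of affine $(d-1)$-planes, so $n\ge d(m-d+1)>dm/2$.

Finally, suppose that $N$ is closed. Given a continuous $f:M\to\R/\Z$, summing $f$ over $\mu(y)$ defines $\hat f:N\to\R/\Z$. This induces a homomorphism $H^1(M;\Z)\to H^1(N;\Z)$, which we claim is injective. Suppose that $f$ has nonzero degree on a loop $\gamma$, while $\hat f$ lifts to $\phi:N\to\R$. Fix $y\in N$. If $m\ge2$, let $g_t$ push one point of $\sigma(y)$ around a loop freely homotopic to $\gamma$, keeping the others fixed. If $m=1$, let $g_t$ be a full rotation. Then $\phi(g_1^{j+1}y)-\phi(g_1^jy)$ is a nonzero number independent of $j$. This is impossible, since $\phi$ is bounded.
\end{proof}

\section{Application: Euler characteristics}\label{sec:euler}

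\begin{proof}[Proof of Corollary \ref{cor:euler}]
Let $c=|\chi(M)|$. By Hopf's theorem, there is a smooth vector field $\xi$ on $M$ whose zero set $X$ has exactly $c$ points, and which is given in coordinates near each of them by the same matrix $\mathrm{diag}(\pm1,1,\dots,1)$. Let $f_t$ be its flow. The periods of nonconstant closed orbits are bounded away from zero \cite{Yorke}. So we can fix $t>0$ such that every $f_t$-invariant set with at most $k$ points lies in $X$.

By Theorem \ref{thm:all}, the fixed set of $f_t$ in $N$ is the disjoint union of the compact sets $\Fix(f_t)\cap\sigma^{-1}(S)$, where $S\subset X$ and $1\le|S|\le k$. Let $I(S)$ be the fixed point index of this set. The Lefschetz--Hopf theorem \cite[VII.6]{Dold} gives $\chi(N)=\sum_SI(S)$. If $c=0$ we are done, so assume $c>0$, and hence $m\ge2$.

If $|S|=|S'|$, there is a smooth $g\in G$ with $g(S)=S'$ and $g_*\xi=\xi$ near $S'$. (Orientations cause no difficulty, since the local model commutes with a reflection.) By locality, $gf_tg^{-1}$ and $f_t$ act in the same way on all points whose support is near $S'$. These points form a neighborhood of $\sigma^{-1}(S')$. The index is invariant under conjugation, so $I(S)=I(S')$. Thus $\chi(N)$ is an integer combination of $\binom c1,\dots,\binom ck$. The result follows from the identity $j\binom cj=c\binom{c-1}{j-1}$.
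\end{proof}

\section{Examples}\label{sec:examples}

In this section $G=\Diff_0^\infty(M)$. We use two operations on smooth actions. The first is the {\em blow-up} of a closed invariant submanifold, which replaces it with the bundle of rays in its normal bundle. The action lifts smoothly, and is given on the new boundary by the normal derivative. The second is gluing along boundaries, as in Parkhe \cite{Parkhe}. We recall the proof, since we also need a version with corners.

\begin{lem}\label{lem:glue}
Let $G$ act smoothly on a compact, possibly disconnected manifold $W$, and let $\iota$ be a smooth, free, equivariant involution of $\partial W$. Then $W/\iota$ has a smooth structure, unchanged on the interior of $W$, for which the action is smooth. The same holds if $W$ has corners and $\iota$ is defined on a single embedded boundary face.
\end{lem}

\begin{proof}
Take collar coordinates $(u,t)$ along the boundary or face. For small $t$, an element $g$ acts by $(u,t)\mapsto(h(u,t),te^{a(u,t)})$, with $h,a$ smooth and $h(u,0)=gu$. Introduce a new collar coordinate $s$ by $t=\exp(-e^{1/s})$. Then the second component of the map becomes
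\[s'=\frac{s}{1+s\log(1-a(u,t)e^{-1/s})}.\]
Both $t$ and $s'-s$ are smooth functions of $(u,s)$ which vanish to infinite order at $s=0$. So $g$ is infinitely tangent there to $(u,s)\mapsto(gu,s)$. It is therefore smooth on the two-sided collar obtained by identifying $(u,-s)$ with $(\iota u,s)$. The same formulas show continuity in $g$.
\end{proof}

\subsection{Sharpness of the virtual fibering theorem}
Let $W_2$ be obtained by blowing up the diagonal of $M\times M$ and dividing by the exchange of factors, which now acts freely. Its boundary is the bundle of tangent lines to $M$. The double of $W_2$ is a closed $2m$-manifold with a smooth action. It has no equivariant map to $M$, since the stabilizer of an interior point of $W_2$ exchanges the two points of its support. So the double cover in Theorem \ref{thm:virtual} cannot be omitted. To rule out all covers, we use the following.

\begin{obs}\label{obs:loop}
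Suppose that along some null-homotopic loop in $N$ the support has constant cardinality, and its points are permuted with no fixed point. Then no cover of $N$ to which the action lifts has a continuous equivariant map $p$ to $M$.
\end{obs}

\begin{proof}
If $y'$ lies over $y$, then the path connected group $G(M-\sigma(y))$ fixes $y'$, so $p(y')\in\sigma(y)$. The loop lifts to a loop, along which $p$ would select a point of the support continuously.
\end{proof}

\para{Cyclic triples}
Let $Q$ be a closed, connected manifold of dimension at least two, with a smooth action of $G$. The group $\Z/3$ permutes the factors of $Q^3$, freely away from the small diagonal $\Delta$. The normal bundle of $\Delta$ is $TQ\otimes\C$, on which $\Z/3$ acts by cube roots of unity and $G$ acts complex linearly. Blow up $\Delta$ and divide by the resulting free action of $\Z/3$, to obtain a manifold $W$. The circle $T=\mathrm U(1)/(\Z/3)$ acts freely on $\partial W$, commuting with $G$. By Lemma \ref{lem:glue}, $G$ acts smoothly on the closed manifold
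\[Y(Q)=W\cup(\partial W\times_TD^2),\qquad\dim Y(Q)=3\dim Q.\]

Since $\Delta$ has codimension at least four, $\pi_1(W)=\pi_1(Q)^3\rtimes\Z/3$. Attaching the disc bundle kills the normal closure of a $T$-orbit, which represents a generator of $\Z/3$. This identifies the three commuting copies of $\pi_1(Q)$. Hence
\begin{equation}\label{eq:pi1}
\pi_1(Y(Q))\cong H_1(Q;\Z),
\end{equation}
and a loop $(\alpha,\beta,\gamma)$ in $Q^3-\Delta$ corresponds to the class $\alpha+\beta+\gamma$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
It suffices to treat $n=\nu(m)$, since we may then multiply by a torus with the trivial action. The last sentence of the theorem follows from the others, because a bundle projection from a closed connected manifold to $M$ has image of finite index in $\pi_1(M)$.

\para{Case $m\ge3$}
Take $N=Y(M)$. In a chart, consider the triple with vertices
\[t\bigl(\cos(\theta+2\pi j/3),\ \sin(\theta+2\pi j/3),\ 0,\dots,0\bigr),\qquad j=0,1,2.\]
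As $\theta$ runs from $0$ to $2\pi/3$, this traces a loop in $W$ which permutes the three support points cyclically. As $t\to0$ the loop tends to a $T$-orbit, which bounds a disc in $N$. Now apply Observation \ref{obs:loop} and \eqref{eq:pi1}.

\para{Case $m=2$}
Let $D$ be the bundle of rays of nonzero positive semidefinite symmetric tensors in $TM\otimes TM$. It is a closed disc bundle over $M$ with a smooth action of $G$. The map $v\mapsto v\otimes v$ identifies $\partial W_2$ equivariantly with $\partial D$. Take $N=W_2\cup D$. Turning a pair of nearby points through the angle $\pi$ gives a loop which exchanges them. This loop is homotopic to a fiber of $\partial D\to M$, so Observation \ref{obs:loop} applies.

Since $D$ is the mapping cylinder of $\partial W_2\to M$, the manifold $N$ is homeomorphic to the space obtained from $W_2$ by collapsing these fibers. This is $\Sym^2(M)$, whose fundamental group is $H_1(M;\Z)$. For $M=S^2$ it is $\C\mathrm P^2$.

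\para{Case $m=1$}
Let $M=\R/\Z$. Using lifts to $\R$, the group $G$ acts smoothly on
\[\{x_1\le x_2\le x_3\le x_1+1\}\big/\bigl((x_1,x_2,x_3)\sim(x_2,x_3,x_1+1)\bigr).\]
This quotient of a triangular prism has a single edge, $x_1=x_2=x_3$. Blowing it up gives a compact manifold with corners, with two faces. One is the annulus $\mathbb A$ of \eqref{eq:annulus}, made of the triples $(a,a,b)$. The other is $S^1\times[0,1]$, whose second coordinate $\lambda$ is the limit of $(x_2-x_1)/(x_3-x_1)$. On this second face, $G$ acts only on the first factor.

The free involution $(a,b)\mapsto(b,a+1)$ of $\mathbb A$ exchanges the corner points $(x,0)$ and $(x,1)$ of the second face. Apply Lemma \ref{lem:glue}, using a collar of $\mathbb A$ which restricts on the second face to the product collars given by $\lambda$ and $1-\lambda$. We obtain a smooth action on a manifold with boundary $S^1\times S^1$, where $G$ acts only on the first factor. Glue in $S^1\times D^2$ to obtain $N$.

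As in the previous case, $N$ is homeomorphic to the space obtained by collapsing each boundary circle $\{x\}\times S^1$ instead. That space is $\exp_3(S^1)$, which is $S^3$ by a theorem of Bott \cite{Bott}. So $N$ has only trivial covers. It has no continuous equivariant map to $S^1$, since such a map would have degree one on the loop traced by a point under a full rotation.
\end{proof}

\subsection{Actions on simply connected manifolds}
We prove Theorem \ref{thm:sc} by gluing two manifolds along a submanifold on which they prescribe incompatible multiplicities. For this we need to match the normal bundles. Call a vector bundle with a smooth, fiberwise linear action of $G$ {\em triangular} if it has an invariant filtration whose successive quotients are oriented line bundles.

\begin{lem}\label{lem:neck}
Let $\xi$ be a triangular bundle of rank $q$ over a closed manifold $\Sigma$. There is a smooth action on $\Sigma\times S^{q-1}\times[0,1]$, covering the action on $\Sigma$, which is the action on the rays of $\xi$ at one end, and is trivial on the sphere factor at the other.
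\end{lem}

\begin{proof}
In a trivialization adapted to the filtration, the action on $\xi$ is given by a cocycle $c(g,u)$ with values in the group of upper triangular matrices with positive diagonal. Choose smooth functions $\kappa,\lambda:[0,1]\to[0,1]$ which fix both endpoints, with $\kappa=1$ wherever $\lambda\neq0$. Let $\theta_t$ raise the diagonal entries of a matrix to the power $\kappa(t)$, and multiply the $(i,j)$ entry by $\lambda(t)^{j-i}$ for $i<j$. Each $\theta_t$ is a homomorphism of this group, $\theta_0$ is trivial, and $\theta_1$ is the identity. Set $g(u,[v],t)=(gu,[\theta_t(c(g,u))v],t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sc}]
For $m=1$, take the product of the action on $S^3$ above with the trivial action on $S^7$. So let $m\ge2$. Let $E$ be a component of the bundle of complete flags in $TM$ with oriented successive quotients $L_1,\dots,L_m$. It is a closed manifold of dimension $e=m(m+1)/2$. The pullback of $TM$ to $E$ is filtered with quotients $L_i$, and the vertical tangent bundle is filtered with quotients $\mathrm{Hom}(L_i,L_j)$ for $i<j$. So $TE$ is triangular.

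Let $Y=Y(E\times S^2)$, where $G$ acts trivially on $S^2$, as it will on $S^e$ below. Put $\pi=\pi_1(E)$ and $H=H_1(E;\Z)$, so that $\pi_1(Y)=H$. Fix distinct points $s_1,s_2,s_3\in S^2$, and embed $\Sigma=E^3$ equivariantly in $X_1=Y\times S^e$ and in $X_2=Y\times E$ by
\begin{align*}
i_1(a,b,c)&=\bigl([(a,s_1),(b,s_2),(c,s_3)],\ *\bigr),\\
i_2(a,b,c)&=\bigl([(a,s_1),(a,s_2),(b,s_3)],\ c\bigr).
\end{align*}
These triples avoid the diagonal. The first normal bundle is the trivial bundle of rank $e+6$. The second is the sum of $\R^6$ with the pullback of $TE$ from the first factor of $\Sigma$. Both are triangular.

Blow up the two copies of $\Sigma$, and join the resulting boundaries by the two cylinders given by Lemma \ref{lem:neck}, placed end to end. By Lemma \ref{lem:glue}, we get a nontrivial smooth action on a closed, connected manifold $N$ of dimension $4e+6=2m(m+1)+6$. Since $\Sigma$ has codimension at least three, van Kampen's theorem and \eqref{eq:pi1} show that $\pi_1(N)$ is the pushout of $H\leftarrow\pi^3\to H\times\pi$, where
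\[i_{1*}(\alpha,\beta,\gamma)=\alpha+\beta+\gamma,\qquad i_{2*}(\alpha,\beta,\gamma)=(2\alpha+\beta,\gamma).\]
The map $i_{2*}$ is onto, so the pushout is $H/i_{1*}(\ker i_{2*})$. For each $\alpha\in\pi$, the element $(\alpha,\alpha^{-2},1)$ lies in $\ker i_{2*}$ and is sent by $i_{1*}$ to $-\alpha$. Hence $\pi_1(N)$ is trivial.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bott} R. Bott, \emph{On the third symmetric potency of $S_1$}, Fund. Math. 39 (1952), 264--268.

\bibitem{Bredon} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{Chen} L. Chen, \emph{Actions of homeomorphism groups of manifolds admitting a nontrivial finite free action}, arXiv:1909.12515.

\bibitem{CM} L. Chen and K. Mann, \emph{Structure theorems for actions of homeomorphism groups}, Duke Math. J. 172 (2023). References are to arXiv:1902.05117.

\bibitem{Dold} A. Dold, \emph{Lectures on algebraic topology}, Springer, 1972.

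\bibitem{Ghys} \'E. Ghys, \emph{Prolongements des diff\'eomorphismes de la sph\`ere}, Enseign. Math. 37 (1991), 45--59.

\bibitem{HH} W.-C. Hsiang and W.-Y. Hsiang, \emph{Differentiable actions of compact connected classical groups I}, Amer. J. Math. 89 (1967), 705--786.

\bibitem{Hurtado} S. Hurtado, \emph{Continuity of discrete homomorphisms of diffeomorphism groups}, Geom. Topol. 19 (2015), 2117--2154.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{Parkhe} K. Parkhe, \emph{Smooth gluing of group actions and applications}, Proc. Amer. Math. Soc. 143 (2015), 203--212.

\bibitem{Rubin} M. Rubin, \emph{On the reconstruction of topological spaces from their groups of homeomorphisms}, Trans. Amer. Math. Soc. 312 (1989), 487--538.

\bibitem{Smith} L. Smith, \emph{Transfer and ramified coverings}, Math. Proc. Cambridge Philos. Soc. 93 (1983), 485--493.

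\bibitem{ThurstonFol} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974), 304--307.

\bibitem{ThurstonStab} W. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974), 347--352.

\bibitem{Yorke} J. A. Yorke, \emph{Periods of periodic solutions and the Lipschitz constant}, Proc. Amer. Math. Soc. 22 (1969), 509--512.

\end{thebibliography}

\end{document}
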